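\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\re}{\mathrm{re}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{uthm}{Theorem}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
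\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Admissibility of modular invariant highest weight modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L(\lambda)$ be an irreducible highest weight module for an affine Kac--Moody algebra. We show that its character, as a function of $\tau$ and the Cartan variables, is modular invariant if and only if $\lambda$ is admissible or $\lambda+\rho$ is a multiple of the null root. This proves the Kac--Wakimoto conjecture on modular invariant representations, in its form for full characters, in all twisted and untwisted types. More generally, at a non-critical level, if the modular transforms of the character span a finite dimensional space, then its numerator is a sum of theta series with polynomial coefficients, and we bound the degree of these polynomials from below. As an application, a simple affine vertex algebra with modular invariant vacuum character is rational in category $\cO$.
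\end{abstract}

\tableofcontents

\section{Introduction}

Let $\fg$ be an affine Kac--Moody algebra. Kac and Peterson \cite{KP} showed that the characters of its integrable highest weight modules are modular invariant, and one would like to know all of the irreducible highest weight modules $L(\lambda)$ that share this property. In 1988, Kac and Wakimoto \cite{KW1} found a much larger class, the admissible modules, which they classified in \cite{KW2}. They conjectured that nothing is missing.

\begin{conj}
At a non-critical level, every modular invariant $L(\lambda)$ is admissible.
\end{conj}

Our main theorem proves this conjecture, where modular invariance refers to the full character $\chi_\lambda(\tau,z)$. It also covers the critical level, where the only modular invariant module is $L(-\rho)$, up to a shift of the grading. The hypothesis can be relaxed considerably. We allow any weight, any multiplier and any subgroup of finite index, and we allow $\chi_\lambda$ to mix with finitely many other characters.

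Kac and Wakimoto settled type $A_1^{(1)}$ in \cite{KW1}, and we know of no proof in higher rank. The characters of all non-critical $L(\lambda)$ were determined by Kashiwara and Tanisaki \cite{KT1}, but their formula is an infinite sum of inverse Kazhdan--Lusztig polynomials, and its modular behavior is not visible. Gorelik and Serganova \cite{GS} studied modules whose numerators are skew-invariant under a reflection subgroup of the Weyl group. Modular invariance will give us only translations, so their condition is not available at the outset. For $C_2$-cofinite vertex operator algebras, Wang and Yang \cite{WY} recently deduced rationality from modular invariance of one-point functions, but simple affine vertex algebras at non-integrable levels are not $C_2$-cofinite. In the opposite direction, Arakawa, van Ekeren and Li \cite{AvEL} prove modular invariance theorems for quasi-lisse vertex algebras.

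The proof has two steps. The first is a version of the Moore--Seiberg--Huang argument \cite{MS,H}, which we take from the work of Carnahan and Miyamoto on fixed-point subalgebras \cite[\S5.3]{CM}. They consider a function of two points on a torus. Moving one point by $1$ produces a phase, and a modular transformation converts this into information about moving the point by $\tau$. When the transform involves only ordinary traces, that information forces rigidity. We let the Cartan variable $z$ play the role of the relative position of the two points. The shift by $\tau$ is then a translation in the affine Weyl group, and the argument shows that the coefficients in the numerator of $\chi_\lambda$ are periodic. The simplest form of this step is also familiar from the theory of elliptic genera \cite{KYY}.

The second step shows that periodic coefficients occur only for admissible weights. The main difficulty comes from singular weights, where each coefficient is an alternating sum of values of inverse Kazhdan--Lusztig polynomials. We do not compute these sums, but we determine their signs. Along a lattice of translations, the sign is that of a product of linear forms, one for each positive real root orthogonal to $\lambda+\rho$. A nonzero constant cannot follow this pattern unless there are no such roots.

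One may also consider the one-variable specializations $\Tr q^E$ of a character, as is done in \cite{KW1}. Their modularity is a weaker hypothesis than ours. At the critical level it is strictly weaker, since all generic critical modules have the same specializations as $L(-\rho)$, up to powers of $q$. We do not decide whether it implies admissibility at non-critical levels.

The paper is arranged as follows. Notation is fixed in \S2. In \S3 we put the Kashiwara--Tanisaki theorem in the form we need and check convergence. In \S4 we prove the sign rule and deduce admissibility from periodicity, with no use of the modular group. In \S5 we give the Moore--Seiberg--Huang argument and prove the main theorem. In \S6 we specialize to affine vertex algebras.

\subsection{Main results}

In these statements $\fg$ is any affine Kac--Moody algebra, $\delta$ is its null root, and $M$ is the lattice of translations in its Weyl group. The action $\chi\mapsto\chi|\gamma$ is recalled in \eqref{eq:slash}.

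\begin{uthm} (Theorem \ref{thm:main})
For any weight $\lambda$, the following are equivalent.
\begin{enumerate}
\item $\lambda$ is admissible, or $\lambda+\rho\in\bC\delta$.
\item $L(\lambda)$ is modular invariant.
\item There are finitely many irreducible characters of the same level as $\lambda$ whose span over the meromorphic functions of $\tau$ contains $\chi_\lambda|\gamma$ for all $\gamma$ in a finite index subgroup of $SL_2(\bZ)$.
\item For a single $\gamma=\mat abcd\in SL_2(\bZ)$ with $c\neq0$, the function $\chi_\lambda|\gamma$ is periodic in $z$ under a finite index sublattice of $M$.
\end{enumerate}
\end{uthm}

Some non-admissible characters become modular after logarithmic companions are added. The next result describes their shape.

\begin{uthm} (Theorem \ref{thm:log})
Suppose $\lambda$ has non-critical level $k$, and the transforms of $\chi_\lambda$ under a finite index subgroup of $SL_2(\bZ)$ span a finite dimensional space over the meromorphic functions of $\tau$. Then $k+h^\vee$ is a positive rational number, and the numerator of $\chi_\lambda$ is a finite sum of theta series with polynomial coefficients. If $\lambda$ is not admissible, the largest degree of these polynomials is positive, and is at least the number of positive real roots orthogonal to $\lambda+\rho$.
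\end{uthm}

\section{Notation and conventions}

We follow \cite{K}. Let $\fg$ have Cartan subalgebra $\fh$, simple roots $\alpha_0,\ldots,\alpha_r$, roots $\Delta$, positive real roots $\Delta_+^\re$, Weyl group $W$, Weyl vector $\rho$ and dual Coxeter number $h^\vee$. Set $Q_+=\sum_i\bZ_{\geq0}\alpha_i$. The normalized invariant form is written $(\cdot|\cdot)$, and $|\mu|^2$ means $(\mu|\mu)$, also for complex $\mu$. We have $\fh^*=\bar\fh\oplus\bC\delta\oplus\bC\Lambda_0$ with $\dim\bar\fh=r$, and
\[ \mu=\bar\mu+(\mu|\Lambda_0)\delta+(\mu|\delta)\Lambda_0 . \]
We call $\bar\mu$ the finite part of $\mu$ and $(\mu|\delta)$ its level. The set of real roots is stable under addition of $6\bZ\delta$, and their finite parts form a finite set of nonzero vectors.

For $\beta\in\bar\fh$, the translation
\[ t_\beta(\mu)=\mu+(\mu|\delta)\beta-\left((\mu|\beta)+\tfrac12|\beta|^2(\mu|\delta)\right)\delta \]
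is an isometry of determinant $1$. The $\beta$ with $t_\beta\in W$ form a lattice $M$, and these translations have finite index in $W$. The finite parts of the roots span $M\otimes\bQ$, the form is rational and positive definite on this space, and $(\alpha|\beta)\in\bZ$ for $\alpha\in\Delta$ and $\beta\in M$. A \emph{sublattice} will always mean a subgroup of finite index in $M$.

We fix $\lambda\in\fh^*$ of level $k$, and set
\[ \kappa=k+h^\vee=(\lambda+\rho|\delta),\qquad v_0=\bar\lambda+\bar\rho,\qquad \Phi=\{\alpha\in\Delta_+^\re\mid(\lambda+\rho|\alpha)=0\}. \]
The level is critical if $\kappa=0$. Let $\Delta(\lambda)$ be the set of real roots $\alpha$ with $2(\lambda+\rho|\alpha)/|\alpha|^2\in\bZ$, and let $\Delta_+(\lambda)$ be the set of positive ones. The weight $\lambda$ is \emph{admissible} if
\begin{enumerate}
\item $(\lambda+\rho|\alpha)>0$ for all $\alpha\in\Delta_+(\lambda)$, and
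\item $\bQ\Delta(\lambda)=\bQ\Delta$.
\end{enumerate}

We write $V(\lambda)$ for the Verma module, $L(\lambda)$ for its irreducible quotient, and $\chi_\lambda=\ch L(\lambda)$. The numerator of $\chi_\lambda$ is
\[ N_\lambda=e^\rho\prod_{\alpha>0}(1-e^{-\alpha})^{\mult\alpha}\,\chi_\lambda=\sum_\mu m(\mu)e^\mu , \]
so that $\chi_\lambda=N_\lambda/N_0$. The coefficients $m(\mu)$ are integers and $m(\lambda+\rho)=1$. By \cite[Proposition 9.8]{K},
\begin{equation}\label{eq:casimir}
m(\mu)\neq0\quad\Longrightarrow\quad\mu\in\lambda+\rho-Q_+\ \text{ and }\ |\mu|^2=|\lambda+\rho|^2 .
\end{equation}

Let $\cH$ be the upper half-plane, and put $q^s=e^{2\pi is\tau}$. We regard $e^\mu$ as the function $q^{-(\mu|\Lambda_0)}e^{2\pi i(\bar\mu|z)}$ of $(\tau,z)\in\cH\times\bar\fh$. By Lemma \ref{lem:holomorphic} below, this makes $\chi_\lambda$ a meromorphic function. For $k\in\bC$, the group $SL_2(\bZ)$ acts on such functions on the right by
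\begin{equation}\label{eq:slash}
(f|_k\gamma)(\tau,z)=\exp\left(-\frac{\pi ikc|z|^2}{c\tau+d}\right)f\left(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\right),\qquad\gamma=\mat abcd .
\end{equation}
We omit the subscript, which is always $k$ for $\chi_\lambda$, $\kappa$ for $N_\lambda$, and $h^\vee$ for $N_0$. Let $\cK$ be the field of meromorphic functions of $\tau\in\cH$.

\begin{defn}\label{def:modular}
In each of the following conditions, $\Gamma$ is some finite index subgroup of $SL_2(\bZ)$.
\begin{enumerate}
\item $L(\lambda)$ is \emph{modular invariant} if $q^s\chi_\lambda$ is fixed by $\Gamma$ for some $s\in\bC$.
\item $\chi_\lambda$ satisfies \emph{NPT} if there are weights $\lambda_1,\ldots,\lambda_n$ of level $k$ such that $\chi_\lambda|\gamma\in\sum_j\cK\chi_{\lambda_j}$ for all $\gamma\in\Gamma$.
\item $\chi_\lambda$ has \emph{finite type} if the $\cK$-span of $\{\chi_\lambda|\gamma\}_{\gamma\in\Gamma}$ is finite dimensional.
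\end{enumerate}
\end{defn}

Each condition implies the next. The name of the second is borrowed from the analogous ``no pseudo-trace'' condition in \cite{CM}.

\section{Adapting known results}

We collect what we need about Kazhdan--Lusztig polynomials and about the functions $N_\lambda$.

\subsection{The Kashiwara--Tanisaki formula}

The reflections $s_\alpha$ with $\alpha\in\Delta(\lambda)$ generate a Coxeter group $W(\lambda)$, with positive roots $\Delta_+(\lambda)$ and length function
\[ \ell(y)=\#\{\alpha\in\Delta_+(\lambda)\mid y\alpha<0\}. \]
In any Coxeter group, let $P_{x,y}$ be the Kazhdan--Lusztig polynomials. The inverse polynomials $Q_{x,y}$ vanish unless $x\leq y$ in the Bruhat order, and are defined by
\begin{equation}\label{eq:inverse}
\sum_{x\leq y\leq x'}(-1)^{\ell(y)-\ell(x)}Q_{x,y}P_{y,x'}=\delta_{x,x'} .
\end{equation}
We use the following two cases of \cite[Theorem 1.1]{KT1}. The facts about integral Weyl groups are in \S2 of that paper.

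\begin{thm}[Kashiwara--Tanisaki]\label{thm:KT}
Let $\fg$ be any affine Kac--Moody algebra.
\begin{enumerate}
\item Suppose $\kappa\in\bQ_{>0}$. The orbit $W(\lambda)(\lambda+\rho)$ contains a unique $\nu$ with $(\nu|\alpha)\geq0$ for all $\alpha\in\Delta_+(\lambda)$. Its stabilizer $W_J$ in $W(\lambda)$ is finite, and is generated by a set $J$ of simple reflections of $W(\lambda)$. If $w$ is the longest element with $w\nu=\lambda+\rho$, then
\[ N_\lambda=\sum_{y\in W(\lambda)}(-1)^{\ell(y)-\ell(w)}Q_{w,y}(1)\,e^{y\nu}. \]
\item For $x\in W$, with lengths and polynomials taken in $W$,
\[ \ch L(-x\rho-\rho)=\sum_{y\leq x}(-1)^{\ell(x)-\ell(y)}P_{y,x}(1)\,\ch V(-y\rho-\rho). \]
\end{enumerate}
\end{thm}

If $\kappa$ is rational, then there is an integer $n>0$ such that
\begin{equation}\label{eq:delta-shift}
\Delta(\lambda)+n\bZ\delta=\Delta(\lambda).
\end{equation}
Indeed, any multiple $n$ of $6$ with $2\kappa n/|\alpha|^2\in\bZ$ for all real roots $\alpha$ will do. The Cartan matrix of $\Delta(\lambda)$ is symmetrizable and positive semidefinite, so its components have finite or affine type. The roots $\alpha$ and $\alpha+jn\delta$ are not orthogonal, so no component has finite type. Thus, for rational $\kappa$, the group $W(\lambda)$ is a finite product of Weyl groups of affine Kac--Moody algebras.

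The second assertion of the next lemma is an instance of positivity for parabolic Kazhdan--Lusztig polynomials, for which see \cite{KT2}. We derive it from Theorem \ref{thm:KT} so that the conventions can be checked.

\begin{lem}\label{lem:positivity}
Let $W'$ be a finite product of Weyl groups of affine Kac--Moody algebras, let $W_J$ be a finite standard parabolic subgroup, and let $w,y\in W'$.
\begin{enumerate}
\item If $w\leq y$, then $Q_{w,y}(1)\geq1$.
\item If $y$ is the longest element of $yW_J$, then $\sum_{u\in W_J}(-1)^{\ell(u)}Q_{w,yu}(1)\geq0$.
\end{enumerate}
\end{lem}
\begin{proof}
Both quantities are multiplicative in products, so we may assume that $W'$ is the Weyl group of one affine algebra, and work with modules for that algebra. Write $V_x=V(-x\rho-\rho)$ and $L_x=L(-x\rho-\rho)$. Inverting Theorem \ref{thm:KT}(2) by means of \eqref{eq:inverse} gives
\[ [V_y:L_w]=Q_{w,y}(1). \]
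If $\alpha>0$ and $\ell(s_\alpha x)<\ell(x)$, then $2(-x\rho|\alpha)/|\alpha|^2$ is a positive integer. A Bruhat chain from $y$ down to $w$ therefore satisfies the Kac--Kazhdan criterion \cite[Theorem 2]{KK} for $L_w$ to be a subquotient of $V_y$. This proves the first claim.

For the second claim, $y^{-1}$ is the longest element of $W_Jy^{-1}$, so $-y^{-1}\rho-\rho$ is dominant integral for the Levi subalgebra attached to $J$. By Weyl's character formula, the parabolic Verma module with this highest weight has character $\sum_{u\in W_J}(-1)^{\ell(u)}\ch V_{u^{-1}y^{-1}}$. Since $Q_{x^{-1},x'^{-1}}=Q_{x,x'}$, the sum in question is the multiplicity of $L_{w^{-1}}$ in this module.
\end{proof}

\subsection{Convergence and the known invariant modules}

\begin{lem}\label{lem:holomorphic}
For every $\lambda$, the series $N_\lambda$ converges absolutely and locally uniformly on $\cH\times\bar\fh$.
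\end{lem}
\begin{proof}
Suppose $|e^{-\alpha_i}(\tau_0,z_0)|<1$ for all $i$. The coefficients of $\chi_\lambda$ are bounded by those of $\ch V(\lambda)$, and $\sum_{\alpha>0}(\mult\alpha)|e^{-\alpha}|$ converges at $(\tau_0,z_0)$. Hence $N_\lambda$ converges absolutely there. The set of such points is a nonempty cone, so $\im\tau_0$ may be taken arbitrarily small.

Let $m(\lambda+\rho-\eta)\neq0$, and write $\eta=\bar\eta+n\delta$, so that $n\geq0$. By \eqref{eq:casimir} we have $|\bar\eta|^2=2(v_0|\bar\eta)+2\kappa n$, and so $|\bar\eta|=O(1+\sqrt n)$. On a compact set where $\im\tau\geq2\im\tau_0$, it follows that
\[ \left|\frac{e^{-\eta}(\tau,z)}{e^{-\eta}(\tau_0,z_0)}\right|\leq\exp\left(-2\pi n\im\tau_0+O(1+\sqrt n)\right), \]
and this is bounded independently of $\eta$.
\end{proof}

By the denominator identity, $N_0=\sum_{x\in W}\det(x)e^{x\rho}$. Up to a power of $q$, this is a finite sum of classical theta functions. Their transformation law (\cite{KP}, \cite[Chapter 13]{K}) gives $N_0|\gamma\in\cK^\times N_0$ for all $\gamma$ in a finite index subgroup. We may therefore replace characters by numerators in parts (2) and (3) of Definition \ref{def:modular}, and we will do so without comment.

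\begin{prop}\label{prop:known}
If $\lambda$ is admissible or $\lambda+\rho\in\bC\delta$, then $L(\lambda)$ is modular invariant.
\end{prop}
\begin{proof}
For admissible $\lambda$ this is the theorem of Kac and Wakimoto \cite{KW1,KW2}. Adding a multiple of $\delta$ to $\lambda$ multiplies $\chi_\lambda$ by a power of $q$, so it remains to consider $\lambda=-\rho$. The Kac--Kazhdan character formula (see \cite{Ku}, and also \cite{Sz} for twisted algebras) states that
\[ \chi_{-\rho}=e^{-\rho}\prod_{\alpha\in\Delta_+^\re}(1-e^{-\alpha})^{-1}. \]
Thus $N_{-\rho}=\prod_{n\geq1}(1-q^n)^{\mult n\delta}$. Up to powers of $q$, this is an eta product of weight $r/2$ and $N_0$ is a theta function of weight $r/2$. Their quotient is fixed by a subgroup of finite index.
\end{proof}

\section{Admissibility from periodicity}

The aim of this section is the following result, which is proved as Theorem \ref{thm:periodic}.

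\begin{uthm}
If $\kappa$ is a nonzero rational number, and $m(t_\beta\mu)=m(\mu)$ for all $\mu$ and all $\beta$ in some sublattice, then $\lambda$ is admissible.
\end{uthm}

\subsection{A sign rule}

\begin{prop}\label{prop:sign}
Suppose $\kappa\in\bQ_{>0}$. For $y\in W(\lambda)$, let $n(y)$ be the number of $\alpha\in\Phi$ with $y\alpha<0$. Then
\[ \det(y)\,(-1)^{n(y)}\,m\big(y(\lambda+\rho)\big)\geq0 . \]
\end{prop}
\begin{proof}
Take $\nu$, $J$ and $w$ as in Theorem \ref{thm:KT}(1). The positive roots $\Delta_J^+$ of $W_J$ are the elements of $\Delta_+(\lambda)$ orthogonal to $\nu$. Since $w$ is the longest element of $wW_J$, it makes all of them negative, and so
\begin{equation}\label{eq:Phi}
w\Delta_J^+=-\Phi .
\end{equation}
Let $y'$ be the longest element of $ywW_J$. Then
\[ \ell(y')=\ell(yw)+\#\{\alpha\in\Delta_J^+\mid yw\alpha>0\}=\ell(yw)+n(y), \]
and hence $(-1)^{\ell(y')-\ell(w)}=\det(y)(-1)^{n(y)}$. The elements of $W(\lambda)$ that take $\nu$ to $y(\lambda+\rho)$ are those of $y'W_J$. Theorem \ref{thm:KT}(1) therefore gives
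\[ m\big(y(\lambda+\rho)\big)=(-1)^{\ell(y')-\ell(w)}\sum_{u\in W_J}(-1)^{\ell(u)}Q_{w,y'u}(1), \]
and the sum is non-negative by Lemma \ref{lem:positivity}(2).
\end{proof}

\subsection{Polynomial coefficients}

It is convenient to treat periodic and polynomial coefficients together.

\begin{defn}
We say that $N_\lambda$ has \emph{polynomial coefficients} if $\kappa\in\bQ\setminus\{0\}$, and there is a sublattice on which the functions $\beta\mapsto m(t_\beta\mu)$, for $\mu\in\fh^*$, are polynomials of bounded degree. We write $D(\lambda)$ for the largest degree that occurs.
\end{defn}

Sublattices are Zariski dense, so $D(\lambda)$ does not depend on the choice of sublattice. For the rest of this section we assume that $N_\lambda$ has polynomial coefficients on a sublattice $M'$, which we shrink when necessary. We let $p$ be the polynomial with
\[ p(\beta)=m\big(t_\beta(\lambda+\rho)\big)\qquad(\beta\in M'). \]
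It is real-valued on $M\otimes\bR$, and $p(0)=1$.

\begin{lem}\label{lem:full-rank}
We have $\kappa>0$ and $\bQ\Delta(\lambda)=\bQ\Delta$. Moreover, $t_\beta\in W(\lambda)$ for all $\beta$ in some sublattice.
\end{lem}
\begin{proof}
The set $B=\{\beta\in M'\mid p(\beta)\neq0\}$ is Zariski dense, so it is unbounded and spans $\bar\fh$. For $\beta\in B$, the vector
\[ \lambda+\rho-t_\beta(\lambda+\rho)=-\kappa\beta+\left((v_0|\beta)+\tfrac12\kappa|\beta|^2\right)\delta \]
lies in $Q_+$ by \eqref{eq:casimir}. Its $\delta$-coefficient is then non-negative, and taking $\beta$ large gives $\kappa>0$.

By Theorem \ref{thm:KT}(1), the same vector lies in $\bZ\Delta(\lambda)$. Hence the finite parts of $\Delta(\lambda)$ span $M\otimes\bQ$. Together with \eqref{eq:delta-shift}, this gives $\bQ\Delta(\lambda)=\bQ\Delta$. Finally, for $\alpha\in\Delta(\lambda)$ and $n$ as in \eqref{eq:delta-shift}, the element $s_{\alpha-n\delta}s_\alpha$ of $W(\lambda)$ is the translation by $2n\bar\alpha/|\alpha|^2$. These vectors generate a sublattice.
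\end{proof}

From now on we assume that $t_\beta\in W(\lambda)$ for all $\beta\in M'$.

\begin{prop}\label{prop:degree}
The highest degree homogeneous part of $p$ is divisible by $\prod_{\alpha\in\Phi}(\alpha|\beta)$. In particular, $D(\lambda)\geq|\Phi|$.
\end{prop}
\begin{proof}
The set $\Phi$ is finite by \eqref{eq:Phi}. After multiplying $M'$ by a large integer, we may assume that for $\alpha\in\Phi$ and $\beta\in M'$, the integer $(\alpha|\beta)$ is either zero or larger than $(\alpha|\Lambda_0)$ in absolute value. In the latter case, the root $t_\beta\alpha=\alpha-(\alpha|\beta)\delta$ is negative exactly when $(\alpha|\beta)>0$.

Put $\pi(\beta)=\prod_{\alpha\in\Phi}(-\alpha|\beta)$. When $\pi(\beta)\neq0$, its sign is thus $(-1)^{n(t_\beta)}$. Since $\det(t_\beta)=1$, Proposition \ref{prop:sign} yields
\[ p(\beta)\pi(\beta)\geq0\qquad\text{for all }\beta\in M'. \]
Let $p_{\mathrm{top}}$ be the highest degree part of $p$. Replacing $\beta$ by $j\beta$ and letting $j\to\infty$, we find that $p_{\mathrm{top}}\pi\geq0$ on $M'$. By homogeneity and continuity, this holds on all of $M\otimes\bR$. A non-negative real polynomial that is divisible by a linear form is divisible by its square, so $(\alpha|\beta)^2$ divides $p_{\mathrm{top}}\pi$ for each $\alpha\in\Phi$.

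It remains to check that no two linear factors of $\pi$ are proportional. Suppose $\bar\alpha=s\bar\alpha'$ with $\alpha,\alpha'\in\Phi$. Then $\alpha-s\alpha'$ is a multiple of $\delta$ that is orthogonal to $\lambda+\rho$, so it vanishes because $\kappa\neq0$. Proportional positive real roots are equal, so $\alpha=\alpha'$.
\end{proof}

\subsection{Admissibility}

\begin{thm}\label{thm:periodic}
If $N_\lambda$ has polynomial coefficients and $D(\lambda)=0$, then $\lambda$ is admissible.
\end{thm}
\begin{proof}
By Lemma \ref{lem:full-rank} we have $\kappa>0$ and $\bQ\Delta(\lambda)=\bQ\Delta$, and by Proposition \ref{prop:degree} the set $\Phi$ is empty. Take $\nu$, $J$ and $w$ as in Theorem \ref{thm:KT}(1). By \eqref{eq:Phi}, the set $J$ is empty, so $(\nu|\alpha)>0$ for all $\alpha\in\Delta_+(\lambda)$, and
\[ m(y\nu)=\pm Q_{w,y}(1)\qquad\text{for all }y\in W(\lambda). \]
It suffices to show that $w=1$.

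Choose $\beta\in M'$ orthogonal to no real root, and put $t=t_\beta$. We claim that $w\leq t^j$ for large $j$. By \eqref{eq:delta-shift}, the elements of $\Delta(\lambda)$ with a given finite part, ordered by their $\delta$-coefficients, form a copy of $\bZ$. The positive roots form an upper segment of it, and $t$ acts on it by a nonzero shift. Counting the positive roots that are made negative, we obtain $\ell(t^j)=j\ell(t)$.

The same description shows that the component of $t$ in each irreducible factor of $W(\lambda)$ has infinite order. Proper standard parabolic subgroups of such a factor are finite, so a reduced word for $t$ contains every simple reflection of $W(\lambda)$. The concatenation of $j$ copies of this word is a reduced word for $t^j$, and every word of length at most $j$ is a subword of it. This proves the claim.

Now $D(\lambda)=0$ and Lemma \ref{lem:positivity}(1) give
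\[ |Q_{w,1}(1)|=|m(\nu)|=|m(t^j\nu)|=Q_{w,t^j}(1)\geq1 . \]
Hence $w\leq1$, so $w=1$.
\end{proof}

\section{Modular invariance}

We now show that the modular conditions imply the hypotheses of the previous section. All operators in this section are taken at level $\kappa$ unless we say otherwise, and $\kappa$ is initially an arbitrary complex number.

\subsection{Shifts along cycles}

For a row vector $u=(\beta,\beta')\in M^2$, define a $\cK$-linear operator on meromorphic functions by
\[ (X_uf)(\tau,z)=\exp\Big(\pi i\kappa\big(|\beta|^2\tau+2(\beta|z)+(\beta|\beta')\big)\Big)\,f(\tau,z+\tau\beta+\beta'). \]
These operators satisfy the usual relations of the Jacobi group (cf. \cite[\S1]{EZ}):
\begin{align}
X_{u_1}X_{u_2}&=e^{\pi i\kappa\left((\beta_1'|\beta_2)-(\beta_1|\beta_2')\right)}X_{u_1+u_2},\label{eq:heisenberg}\\
(X_uf)|\gamma&=X_{u\gamma}(f|\gamma).\label{eq:covariance}
\end{align}
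The first follows by substitution, and for the second it suffices to check $\gamma=\mat1101$ and $\gamma=\mat0{-1}10$. Neither calculation needs $\kappa$ to be an integer.

The two basic shifts act on the numerator by
\begin{equation}\label{eq:two-shifts}
X_{(0,\beta)}N_\lambda=e^{2\pi i(v_0|\beta)}N_\lambda,\qquad
X_{(-\beta,0)}N_\lambda=\sum_\mu m(t_\beta\mu)e^\mu .
\end{equation}
The first formula holds because roots pair integrally with $M$. The second holds because $X_{(\beta,0)}e^\mu=e^{t_\beta\mu}$ for $\mu$ of level $\kappa$. When $\kappa\neq0$, a weight $\mu$ of level $\kappa$ with $|\mu|^2=|\lambda+\rho|^2$ is determined by $\bar\mu$. The coefficient of $e^\mu$ in these series can then be read from their Fourier expansions in $z$.

\begin{lem}\label{lem:rational-level}
Suppose that for each nonzero $\beta\in M$, the functions $\{X_{(j\beta,0)}N_\lambda\}_{j\in\bZ}$ are linearly dependent over $\bC$. Then $\kappa\in\bQ$. If $\kappa=0$, then $\lambda+\rho\in\bC\delta$.
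\end{lem}
\begin{proof}
By \eqref{eq:heisenberg} and \eqref{eq:two-shifts}, the nonzero function $X_{(j\beta,0)}N_\lambda$ is an eigenvector of $X_{(0,\beta)}$ with eigenvalue $e^{2\pi i(v_0|\beta)}e^{2\pi ij\kappa|\beta|^2}$. Linear dependence forces two of these eigenvalues to coincide, so $\kappa\in\bQ$.

Suppose $\kappa=0$, and write $N_\lambda=\sum_vf_v(\tau)e^{2\pi i(v|z)}$. We have $f_{v_0}\neq0$ because $m(\lambda+\rho)=1$. The operator $X_{(j\beta,0)}$ multiplies $f_{v_0}$ by $q^{j(v_0|\beta)}$, and these powers of $q$ are linearly independent unless $(v_0|\beta)=0$. Thus $v_0=0$, and so $\lambda+\rho\in\bC\delta$.
\end{proof}

\subsection{The Moore--Seiberg--Huang argument}

By \eqref{eq:covariance} and \eqref{eq:two-shifts}, the transform of $N_\lambda$ by $\gamma=\mat abcd$ is an eigenvector of $X_{(c\beta,d\beta)}$, the shift along the cycle $c\tau+d$. A linear relation among the transforms lets us compare different cycles.

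\begin{lem}\label{lem:dependence}
If $\chi_\lambda$ has finite type, then the hypothesis of Lemma \ref{lem:rational-level} holds.
\end{lem}
\begin{proof}
Choose $l>0$ such that $\gamma_n=\mat10{nl}1$ lies in $\Gamma$ for all $n\in\bZ$. There is a nontrivial $\cK$-linear relation among the functions $N_\lambda|\gamma_n$. Applying a suitable $\gamma_{-n}$ and dividing by the first nonzero coefficient, we bring it to the form
\[ N_\lambda=F_1+\cdots+F_s,\qquad F_n\in\cK\cdot(N_\lambda|\gamma_n). \]

Fix a nonzero $\beta\in M$. Put $Y_n=X_{(nl\beta,\beta)}$, and let $E_n$ be the sum of the eigenspaces of $Y_n$ with eigenvalues in $\bC$. Then $F_n\in E_n$. By \eqref{eq:heisenberg}, each $E_n$ is stable under all $X_u$. We may therefore choose monic polynomials $g_1,\ldots,g_s$ in succession, such that $g_n(Y_n)$ annihilates $g_{n-1}(Y_{n-1})\cdots g_1(Y_1)F_n$. It follows that
\[ g_s(Y_s)\cdots g_1(Y_1)N_\lambda=0 . \]
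By \eqref{eq:heisenberg} and \eqref{eq:two-shifts}, the function $Y_s^{j_s}\cdots Y_1^{j_1}N_\lambda$ is a nonzero constant multiple of $X_{(j\beta,0)}N_\lambda$, where $j=l\sum_nnj_n$. The largest value of $j$ comes only from the product of the leading terms of the $g_n$. Thus we have a nontrivial relation of the required form.
\end{proof}

\begin{prop}\label{prop:polynomial}
Suppose $\chi_\lambda$ has finite type and $\lambda+\rho\notin\bC\delta$. Then $v_0\in M\otimes\bQ$, and $N_\lambda$ has polynomial coefficients. Moreover, there is a sublattice $M'$ such that for each $\gamma=\mat abcd\in SL_2(\bZ)$ with $c\neq0$, the map
\[ \beta\longmapsto X_{(0,\beta)}(N_\lambda|\gamma) \]
is a polynomial of degree exactly $D(\lambda)$ on $M'$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:rational-level} and \ref{lem:dependence}, we have $\kappa\in\bQ\setminus\{0\}$. Choose a sublattice $M_1$ on which $\kappa(\cdot|\cdot)$ takes even integer values. By \eqref{eq:heisenberg}, the map $u\mapsto X_u$ is a representation of the abelian group $M_1^2$. Let $\cU$ be the $\bC$-span of $\{X_uN_\lambda\mid u\in M_1^2\}$. Each $X_{(0,\beta)}$ is scalar on $\cU$. Each $X_{(\beta,0)}$ satisfies a polynomial equation on $N_\lambda$ by Lemma \ref{lem:dependence}, and hence on $\cU$. Since $M_1$ is finitely generated, $\cU$ is finite dimensional.

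Let $\sigma:M_1^2\to\bC^\times$ be the character of a simultaneous eigenvector in $\cU$. We claim that $\sigma$ has finite order. By \eqref{eq:covariance}, the space $\cU|\gamma$ is spanned by the shifts of $N_\lambda|\gamma$, and it contains an eigenvector with character $u\mapsto\sigma(u\gamma^{-1})$. Choose $\gamma^{(1)},\ldots,\gamma^{(s)}$ such that the functions $N_\lambda|\gamma^{(i)}$ span all $\Gamma$-transforms of $N_\lambda$ over $\cK$. Then
\[ \cU|\gamma\subseteq\sum_i\cK\cdot(\cU|\gamma^{(i)})\qquad\text{for all }\gamma\in\Gamma . \]
The right side has finite dimension over $\cK$, so it contains eigenvectors for only finitely many characters. Hence the $\Gamma$-orbit of $\sigma$ is finite, and $\sigma$ is fixed by $\mat1n01$ and $\mat10n1$ for some $n>0$. This gives $\sigma(\beta,n\beta)=\sigma(\beta,0)$ and $\sigma(n\beta,\beta)=\sigma(0,\beta)$, so $\sigma^n=1$.

It follows that $(M')^2$ acts unipotently on $\cU$ for some sublattice $M'\subseteq M_1$. In particular $X_{(0,\beta)}N_\lambda=N_\lambda$ for $\beta\in M'$, so $v_0$ is rational. Also, $\beta\mapsto X_{(-\beta,0)}N_\lambda$ is a polynomial map from $M'$ to $\cU$. Comparing coefficients in \eqref{eq:two-shifts}, we see that $N_\lambda$ has polynomial coefficients, and that this map has degree $D(\lambda)$. Finally, $(0,\beta)\gamma^{-1}=(-c\beta,a\beta)$, so for $\beta\in M'$ we have
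\[ X_{(0,\beta)}(N_\lambda|\gamma)=(X_{(-c\beta,a\beta)}N_\lambda)|\gamma=(X_{(-c\beta,0)}N_\lambda)|\gamma . \]
This proves the last claim.
\end{proof}

We also need to know that the denominator does not affect periodicity.

\begin{lem}\label{lem:denominator}
There is a sublattice under which $N_0|\gamma$ is periodic in $z$, for every $\gamma\in SL_2(\bZ)$.
\end{lem}
\begin{proof}
Here we use the operators of level $h^\vee$. By the denominator identity, $N_0$ is fixed by every $X_{(\beta,0)}$. Since $\bar\rho$ is rational, \eqref{eq:heisenberg} and \eqref{eq:two-shifts} give a sublattice $M'$ such that $N_0$ is fixed by $X_u$ for all $u\in(M')^2$. By \eqref{eq:covariance}, the same is true of $N_0|\gamma$.
\end{proof}

\begin{prop}\label{prop:single}
Suppose $\lambda+\rho\notin\bC\delta$, and $\chi_\lambda|\gamma$ is periodic in $z$ under a sublattice, for some $\gamma=\mat abcd$ with $c\neq0$. Then $N_\lambda$ has polynomial coefficients and $D(\lambda)=0$.
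\end{prop}
\begin{proof}
By Lemma \ref{lem:denominator}, the function $N_\lambda|\gamma$ is periodic under a sublattice $M'$. By \eqref{eq:covariance}, we have $X_{(-c\beta,a\beta)}N_\lambda=N_\lambda$ for $\beta\in M'$. Hence $X_{(-c\beta,0)}N_\lambda=\sigma(\beta)N_\lambda$ for some $\sigma(\beta)\in\bC^\times$. Every element of $M$ has a nonzero multiple in $cM'$, so Lemma \ref{lem:rational-level} gives $\kappa\in\bQ\setminus\{0\}$.

Comparing the coefficients of $e^{\lambda+\rho}$, we obtain $\sigma(\beta)=m(t_{c\beta}(\lambda+\rho))\in\bZ$. Since $\sigma(\beta)\sigma(-\beta)=1$, we have $\sigma(\beta)=\pm1$. Thus $m(t_\beta\mu)=m(\mu)$ for all $\mu$ and all $\beta\in2cM'$.
\end{proof}

\subsection{Main Theorem}

\begin{thm}\label{thm:main}
Let $\fg$ be an affine Kac--Moody algebra and let $\lambda\in\fh^*$. The following are equivalent.
\begin{enumerate}
\item $\lambda$ is admissible, or $\lambda+\rho\in\bC\delta$.
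\item $L(\lambda)$ is modular invariant.
\item $\chi_\lambda$ satisfies NPT.
\item For some $\gamma=\mat abcd\in SL_2(\bZ)$ with $c\neq0$, the function $\chi_\lambda|\gamma$ is periodic in $z$ under a sublattice.
\end{enumerate}
\end{thm}
\begin{proof}
Proposition \ref{prop:known} shows that (1) implies (2), and clearly (2) implies (3). If (1) holds, then $\bar\lambda\in M\otimes\bQ$, so $\chi_\lambda$ is periodic under a sublattice. By (2), there is a $\gamma$ with $c\neq0$ and $\chi_\lambda|\gamma\in\cK\chi_\lambda$. Thus (1) implies (4). Conversely, (4) implies (1) by Proposition \ref{prop:single} and Theorem \ref{thm:periodic}.

It remains to show that (3) implies (1). Assume (3), and assume $\lambda+\rho\notin\bC\delta$. Since $\chi_\lambda$ has finite type, Proposition \ref{prop:polynomial} applies. Choose $\gamma\in\Gamma$ with $c\neq0$, and let $\beta\in M'$. The map $j\mapsto X_{(0,\beta)}^j(N_\lambda|\gamma)$ is a polynomial, so $N_\lambda|\gamma$ is annihilated by a power of $X_{(0,\beta)}-1$.

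On the other hand, $N_\lambda|\gamma$ is a $\cK$-linear combination of the numerators $N_{\lambda_j}$, and each of these is an eigenvector of $X_{(0,\beta)}$ by \eqref{eq:two-shifts}. Hence $N_\lambda|\gamma$ is also annihilated by a polynomial in $X_{(0,\beta)}$ with distinct roots. It is therefore fixed by $X_{(0,\beta)}$. This holds for all $\beta\in M'$, so $D(\lambda)=0$, and $\lambda$ is admissible by Theorem \ref{thm:periodic}.
\end{proof}

Without NPT, the same argument gives the following.

\begin{thm}\label{thm:log}
Suppose $\kappa\neq0$ and $\chi_\lambda$ has finite type. Then $\kappa\in\bQ_{>0}$ and $\bQ\Delta(\lambda)=\bQ\Delta$. There are a sublattice $M'$, weights $\mu_1,\ldots,\mu_n\in W(\lambda)(\lambda+\rho)$ and polynomials $p_1,\ldots,p_n$ such that
\[ N_\lambda=\sum_{j=1}^n\sum_{\beta\in M'}p_j(\beta)\,e^{t_\beta\mu_j},\qquad\max_j\deg p_j=D(\lambda). \]
If $\lambda$ is not admissible, then $D(\lambda)\geq\max(1,|\Phi|)$.
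\end{thm}
\begin{proof}
By Proposition \ref{prop:polynomial}, the numerator has polynomial coefficients, and Lemma \ref{lem:full-rank} gives the first claim. For small enough $M'$, the translations by $M'$ form a finite index subgroup of $W(\lambda)$. They act freely on $W(\lambda)(\lambda+\rho)$, which contains the support of $N_\lambda$. We take the $\mu_j$ to be orbit representatives, and set $p_j(\beta)=m(t_\beta\mu_j)$. The bound follows from Proposition \ref{prop:degree} and Theorem \ref{thm:periodic}.
\end{proof}

\begin{rem}
By Proposition \ref{prop:polynomial} and Lemma \ref{lem:denominator}, the number $D(\lambda)$ is the degree in $\beta$ of $(\chi_\lambda|\gamma)(\tau,z+\beta)$ on a sublattice, whenever $c\neq0$. It therefore measures the logarithmic terms in the transforms of $\chi_\lambda$.
\end{rem}

\section{Application: simple affine vertex algebras}

Let $\fg$ be the untwisted affinization of a simple Lie algebra $\bar\fg$, and let $k\neq-h^\vee$. The module $L(k\Lambda_0)$ is the simple vertex operator algebra $L_k(\bar\fg)$, and $k$ is called admissible if $k\Lambda_0$ is. We say that $L_k(\bar\fg)$ is rational in category $\cO$ if all of its modules in category $\cO$ are completely reducible. Arakawa \cite{A} proved that this holds for every admissible $k$, as Adamovi\'c and Milas had conjectured. We can now obtain this complete reducibility from a property of one character.

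\begin{cor}
The vacuum character $\chi_{k\Lambda_0}$ of $L_k(\bar\fg)$ satisfies NPT if and only if $k$ is admissible. In particular, if it belongs to a finite set of normalized irreducible characters of level $k$ whose span is stable under $SL_2(\bZ)$, then $L_k(\bar\fg)$ is rational in category $\cO$.
\end{cor}
\begin{proof}
The level is not critical, so the first claim is a case of Theorem \ref{thm:main}. The second then follows from Arakawa's theorem.
\end{proof}

At the other levels, the lower bound on the logarithmic terms is explicit.

\begin{cor}\label{cor:heights}
Suppose $\bar\fg$ is simply laced and $\chi_{k\Lambda_0}$ has finite type. Then $k+h^\vee=a/b$ for coprime positive integers $a$ and $b$, and $D(k\Lambda_0)$ is at least the number of positive roots of $\bar\fg$ whose height is divisible by $a$.
\end{cor}
\begin{proof}
We apply Theorem \ref{thm:log} and Proposition \ref{prop:degree}. For a root $\alpha$ of $\bar\fg$ and $n\in\bZ$, we have
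\[ (k\Lambda_0+\rho\,|\,n\delta-\alpha)=\frac{na}b-\operatorname{ht}\alpha . \]
Hence $\Phi$ consists of one root $n\delta-\alpha$ for each positive $\alpha$ whose height is divisible by $a$.
\end{proof}

\begin{rem}
The bound is attained. For $\bar\fg=D_4,E_6,E_7,E_8$ and $k=-2,-3,-4,-6$, we have $a=4,9,14,24$ respectively, and exactly one positive root has height divisible by $a$. For these vacuum modules, Kac and Wakimoto \cite{KW3} proposed numerators with linear coefficients, and their formulas were proved by Bezrukavnikov, Kac and Krylov \cite{BKK}. Proposition \ref{prop:degree} explains why the linear part of the coefficient of $e^{t_\beta(k\Lambda_0+\rho)}$ is proportional to the pairing of $\beta$ with that root.
\end{rem}

\end{document}
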